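\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{exm}{Example}[section]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\AVR{\mathrm{AVR}}
\def\V{\mathrm{Vol}}
\def\dv{\,d\mathrm{vol}}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Gap Theorem by counting geodesics]{Gap Theorem on Riemannian manifolds by counting geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gap phenomenon of non-negatively curved manifolds through the Morse theory of path spaces. The first main result says that a complete $n$-manifold with non-negative $(n-2)$-th intermediate Ricci curvature is flat if its average scalar curvature decays faster than quadratically along one sequence of concentric balls. This gives the Riemannian analogue of Ni's optimal gap Theorem under non-negative sectional curvature, and under the weak PIC1 condition for $n\geq 4$, with no further hypothesis. The second main result bounds the volume deficit of the universal cover linearly by the asymptotic average curvature. In the case of non-negative sectional curvature and Euclidean volume growth, we obtain the sharp constant.
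\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete connected Riemannian manifold with scalar curvature $\mathcal{R}$. This work concerns the behaviour, as $r\to+\infty$, of the scaling invariant quantity
$$k(x,r)=r^2\fint_{B_g(x,r)}\mathcal{R}\dv_g .$$
We ask how small it can be on a non-negatively curved manifold which is not flat.

The first gap Theorems assumed point-wise curvature decay. They go back to Mok-Siu-Yau \cite{MSY} in the K\"ahler case and to Greene-Wu \cite{GW82} in the Riemannian case, see also \cite{ESS,Drees}. The optimal result in K\"ahler geometry is due to Ni \cite{Ni}: under non-negative bisectional curvature, the decay $k(x_0,r)=o(1)$ at a single point forces flatness.

The Riemannian counterpart was taken up by Chan-Lee \cite{CL}. Using the Ricci flow, they proved flatness when the complex sectional curvature $\mathrm{K}^{\mathbb C}$ is non-negative and
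\begin{equation}\label{CL-cond}
\int_0^{+\infty}s^{-1}k(x,s)\,ds<\e_0(n)\quad\text{for all }x\in M.
\end{equation}
Assuming Euclidean volume growth, they showed that $k(x_0,r)=o(1)$ is enough if the metric is weakly PIC1 and $n\geq4$, or if the sectional curvature $\mathrm{K}$ is non-negative and $n=3$. Deruelle-Lee-Schulze-Simon-Topping \cite{DLSST} extended the first of these results to weakly PIC1 metrics with $\mathrm{K}$ bounded from below. Chan-Lee-Li \cite[Theorem 1.5]{CLL} proved the analogue of Ni's Theorem for three-manifolds with $\Ric\geq0$. The work closest to ours is \cite[Corollary 1.5]{CL2}, where Chan-Lee recently proved it in all dimensions under $\mathrm{K}^{\mathbb C}\geq0$.

In dimension $n\geq 4$, all of these proofs need a curvature condition preserved by the Ricci flow, which $\mathrm{K}\geq0$ is not. We work under a much weaker condition. For $1\leq \ell\leq n-1$, we write $\Ric_\ell\geq0$ if
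$$\sum_{i=1}^{\ell}\mathrm{K}(e,e_i)\geq0\quad\text{for all orthonormal vectors }e,e_1,\dots,e_\ell .$$
The condition becomes weaker as $\ell$ increases. It is $\mathrm{K}\geq0$ for $\ell=1$ and $\Ric\geq0$ for $\ell=n-1$. A weakly PIC1 metric has $\Ric_2\geq0$.

\begin{thm}\label{thm:gap}
Suppose $(M^n,g)$ is a complete manifold with $n\geq3$ and $\Ric_{n-2}\geq0$. If
$$\liminf_{r\to+\infty}k(x_0,r)=0$$
for some $x_0\in M$, then $(M,g)$ is flat. In particular, this applies if
\begin{enumerate}
\item[(i)] $\mathrm{K}\geq0$ and $n\geq3$; or
\item[(ii)] $g$ is weakly $\mathrm{PIC1}$ and $n\geq4$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:gap} contains \cite[Theorems 1.1 and 1.3]{CL} and, for $n\geq3$, \cite[Corollary 1.5]{CL2}. There is no assumption on the volume growth, and the decay is only required along a sequence of radii. To our knowledge, both (i) and (ii) are new for $n\geq4$, even if the lower limit is replaced by a limit.

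The index $n-2$ is optimal for $n\geq 4$. Indeed, $\Ric_{n-2}\geq0$ implies $|\Rm|\leq C_n\mathcal{R}$, so one may equally define $k$ using $|\Rm|$ as in \cite{CL}. Even with that definition, the statement fails under $\Ric_{n-1}\geq0$ in every dimension $n\geq4$, see Example~\ref{ex:Ric}. Together with \cite{CLL}, this settles the whole range for $n\geq 3$: the conditions $\Ric_\ell\geq0$ and $r^2\fint_{B_g(x_0,r)}|\Rm|=o(1)$ force flatness exactly when $\ell\leq n-2$ or $n=3$.

Our second main result measures the size of the gap. Let $(\tilde M,\tilde g)$ be the universal cover, let $\omega_n$ be the volume of the Euclidean unit ball, and let $\AVR(g)=\lim_{r\to+\infty}\V(B_g(x_0,r))/(\omega_nr^n)$.

\begin{thm}\label{thm:quant}
Suppose $(M^n,g)$ is a complete manifold with $n\geq3$ and $\Ric_{n-2}\geq0$. Then for every $x_0\in M$,
\begin{equation}\label{eq:quant}
\liminf_{r\to+\infty}k(x_0,r)\geq c_n\left(1-\AVR(\tilde g)\right),
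\end{equation}
where one can take $c_n=147^{-n}$. Moreover, there is $\e(n)>0$ such that if the left hand side is less than $\e(n)$, then $\tilde M$ has Euclidean volume growth and is diffeomorphic to $\R^n$.
\end{thm}

Under $\mathrm{K}^{\mathbb C}\geq0$, boundedness of $k(x_0,\cdot)$ already gives $\AVR(\tilde g)>0$ by \cite[Theorem 1.2]{CL2}, and this is how the gap Theorem is obtained there. That implication is false under $\mathrm{K}\geq0$, see Example~\ref{ex:collapse}. So the smallness in Theorem~\ref{thm:quant} is necessary when $n\geq4$.

The linear dependence in \eqref{eq:quant} cannot be improved. We do not know the best value of $c_n$ in general, but we can determine it in the following case.

\begin{thm}\label{thm:sharp}
Suppose $(M^n,g)$ is a complete manifold with $n\geq3$, $\mathrm{K}\geq0$ and Euclidean volume growth. Then for every $x_0\in M$,
$$\lim_{r\to+\infty}k(x_0,r)\geq 2n\left(1-\AVR(g)\right).$$
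The constant $2n$ is the best possible.
\end{thm}

The existence of the limit is known \cite{LP,Xu}, and so is its exact value when $n=3$ \cite{Hu3,Xu}. For $\AVR(g)$ close to $1$, Hu \cite[Theorem 1.1]{Hu} proved the inequality up to an error $C_n(1-\AVR(g))^2$. Upper bounds for the curvature integral in terms of $1-\AVR(g)$ are given in \cite{JL,Hu}.

The proofs do not use the Ricci flow. We count the geodesics of index zero between two points and subtract the number of those of index one. Morse theory bounds this difference from above, and in the limit the bound is the volume ratio of $\tilde M$. On the other hand, the average of the difference is a signed integral of the Jacobian of the exponential map. The main new ingredient is Proposition~\ref{prop:Jac}. It bounds this signed Jacobian from below by an expression which is \emph{linear} in the Ricci curvature, even past the first conjugate point. Averaging over the geodesic flow then produces $k(x_0,r)$.

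Several of the tools are classical. Counting geodesics by integrating the Jacobian goes back to Berger-Bott \cite{BB}. Averaging the Ricci curvature by Liouville's Theorem goes back to Berger and Green \cite{Green}; see Kwong \cite{Kwong} for its use in volume estimates. Lemma~\ref{lma:move} is an instance of the stability of persistent homology \cite{CEH}, and the $h$-minimal geodesics below are related to the depth of local minima studied by Nabutovsky-Rotman \cite{NR}.

\section{Some preliminaries on path spaces}

Throughout, $(M^n,g)$ is complete, $x_0\in M$ is fixed, $B(r)=B_g(x_0,r)$ and $V(r)=\V(B(r))$. For $w\in T_xM$, let $\gamma_w(s)=\exp_x(sw)$, $s\in[0,1]$. We denote its Morse index by $\ind(w)$ and put
$$J(w)=|\det(d\exp_x)_w|.$$
We write $|A|$ for the Lebesgue measure of a set $A\subset T_xM$, and also for the Liouville measure $dw\dv$ of a set $A\subset TM$.

\subsection{Morse inequality}

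Let $\Omega_{x,y}$ be the Hilbert manifold of $H^1$ paths $\gamma:[0,1]\to M$ from $x$ to $y$. Its components are the homotopy classes of such paths. Set
$$\|\gamma\|=\Big(\int_0^1|\dot\gamma|^2\,ds\Big)^{1/2},\qquad \Omega^a_{x,y}=\{\gamma\in\Omega_{x,y}:\|\gamma\|<a\}.$$
Note that $\|\gamma\|$ is at least the length of $\gamma$, with equality for constant speed. We use the following standard facts \cite{Kl,Milnor}. The energy $\|\cdot\|^2$ satisfies the Palais-Smale condition, and its critical points are the geodesics. If $y$ is a regular value of $\exp_x$, they are all non-degenerate. In that case, crossing a critical level attaches, up to homotopy, one cell of dimension $\ind(w)$ for each geodesic $\gamma_w$ on that level.

As in \cite{GH}, we let $\sigma*\gamma$ be the path which runs through $\sigma$ and then $\gamma$, in times proportional to $\|\sigma\|$ and $\|\gamma\|$. This operation is continuous and associative, and
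$$\|\sigma*\gamma\|=\|\sigma\|+\|\gamma\|.$$

For $0<a\leq b$, let $\beta_{x,y}(a,b)$ be the number of components of $\Omega^b_{x,y}$ which meet $\Omega^a_{x,y}$. Equivalently, it is the rank of $H_0(\Omega^a_{x,y})\to H_0(\Omega^b_{x,y})$, with real coefficients. Let
$$N^j_{x,y}(a)=\#\{w\in T_xM:\ \exp_xw=y,\ |w|<a,\ \ind(w)=j\}.$$

\begin{lma}\label{lma:Morse}
If $y$ is a regular value of $\exp_x$ and $0<a\leq b$, then
$$N^0_{x,y}(a)-N^1_{x,y}(b)\leq\beta_{x,y}(a,b).$$
\end{lma}
\begin{proof}
We omit $x,y$. There are finitely many geodesics of length at most $b$, and the Morse inequalities give
$$\dim H_0(\Omega^a)\geq N^0(a)-N^1(a),\qquad \dim H_1(\Omega^b,\Omega^a)\leq N^1(b)-N^1(a).$$
Now use the exact sequence $H_1(\Omega^b,\Omega^a)\to H_0(\Omega^a)\to H_0(\Omega^b)$.
\end{proof}

The advantage of $\beta$ over the number of geodesics is that it is stable when an end point moves.

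\begin{lma}\label{lma:move}
If $x\in B(\rho)$, then for all $y\in M$ and $a,h>0$,
$$\beta_{x,y}(a,a+2\rho+h)\leq\beta_{x_0,y}(a+\rho,a+\rho+h).$$
\end{lma}
\begin{proof}
Let $\sigma$ be a minimizing geodesic from $x_0$ to $x$, and let $\bar\sigma$ be its reverse. Consider
$$\Omega^a_{x,y}\xrightarrow{\ \sigma*\ }\Omega^{a+\rho}_{x_0,y}\hookrightarrow\Omega^{a+\rho+h}_{x_0,y}\xrightarrow{\ \bar\sigma*\ }\Omega^{a+2\rho+h}_{x,y}.$$
Shrinking $\sigma$ to its end point $x$ shows that the composition is homotopic to the inclusion. Its rank on $H_0$ is at most that of the middle map.
\end{proof}

\subsection{Monotonicity of volume}

Let $h>0$, $w\in T_{x_0}M$ and $y=\exp_{x_0}w$. We call $w$ \emph{$h$-minimal} if there is no continuous family $c_t\in\Omega_{x_0,y}$, $t\in[0,1]$, such that
\begin{equation}\label{eq:family}
c_0=\gamma_w,\qquad \max_t\|c_t\|<|w|+h,\qquad \|c_1\|<|w|.
\end{equation}
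Let $D_h$ be the set of $h$-minimal vectors. It decreases as $h$ increases, and it contains $w$ whenever $\gamma_w$ is minimizing. Put
$$m_{h,r}(y)=\#\{w\in D_h:\ |w|<r,\ \exp_{x_0}w=y\}.$$

\begin{lma}\label{lma:Dh}
The set $D_h$ is closed, is star-shaped about $0$, and consists of vectors of index zero. Moreover, $\beta_{x_0,y}(r,r+h)\leq m_{h,r}(y)$ for all $y\in M$ and $r>0$.
\end{lma}
\begin{proof}
Suppose $w\notin D_h$ and take $c_t$ as in \eqref{eq:family}. For $w'$ near $w$, let $w_t=(1-t)w'+tw$, and let $\sigma_t$ be the short geodesic from $\exp_{x_0}w_t$ to $\exp_{x_0}w'$. The family $\gamma_{w_t}*\sigma_t$, followed by the family $c_t*\sigma_1$, satisfies \eqref{eq:family} for $w'$ if $w'$ is close enough to $w$. Hence $D_h$ is closed.

For $0<\tau<1$ we have $\gamma_w=\gamma_{\tau w}*\sigma$, where $\sigma$ is the remaining part of the geodesic. If $c_t$ satisfies \eqref{eq:family} for $\tau w$, then $c_t*\sigma$ satisfies it for $w$. Hence $D_h$ is star-shaped. A geodesic of positive index can be shortened by an arbitrarily small variation, so it is not $h$-minimal.

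Finally, let $\mathcal U$ be a component of $\Omega^{r+h}_{x_0,y}$ which meets $\Omega^r_{x_0,y}$. The set $\mathcal U\cap\{\|\cdot\|\leq r\}$ is closed and is preserved by the negative gradient flow of the energy. By the Palais-Smale condition, the energy attains its minimum over $\mathcal U$ at a geodesic $\gamma_w$ with $|w|<r$. A family as in \eqref{eq:family} would stay in $\mathcal U$, so $w\in D_h$. Different components give different vectors $w$.
\end{proof}

By the area formula, we may define
\begin{equation}\label{eq:theta}
\theta_h(r)=\frac1{\omega_nr^n}\int_Mm_{h,r}\dv=\frac1{\omega_nr^n}\int_{D_h\cap\{|w|<r\}}J(w)\,dw .
\end{equation}

\begin{lma}\label{lma:theta}
Suppose $\Ric\geq0$. For every $\e>0$ there are $h,r_0>0$ such that $\theta_h(r)\leq\AVR(\tilde g)+\e$ for all $r\geq r_0$.
\end{lma}
\begin{proof}
If $w\in D_h$, then $\gamma_w$ has no interior conjugate point. So $\tau\mapsto J(\tau w)$ is non-increasing on $[0,1]$ by Bishop's comparison. Since $D_h$ is star-shaped, $J\cdot\mathbf 1_{D_h}$ is non-increasing along every ray from $0$. Therefore $\theta_h(r)$ is non-increasing in $r$.

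The set $\bigcap_hD_h$ consists of those $w$ for which $\gamma_w$ is shortest in its homotopy class, that is, for which its lift to $\tilde M$ is minimizing. By dominated convergence,
$$\lim_{h\to+\infty}\theta_h(r_0)=\frac{\V(B_{\tilde g}(\tilde x_0,r_0))}{\omega_nr_0^n},$$
where $\tilde x_0$ is a lift of $x_0$. Choose first $r_0$ and then $h$ large.
\end{proof}

\section{A-priori estimates along geodesics}

In this section we assume $n\geq3$ and $\Ric_{n-2}\geq0$. We put $\lambda=1$ if $\mathrm{K}\geq0$, and $\lambda=n-2$ otherwise. Let $\mathrm{R}_w=\Rm(\cdot,w)w$ be the Jacobi operator, and let $\mathrm{R}_w^+$ be its positive part.

\begin{lma}\label{lma:alg}
For every $w\in TM$,
$$\Ric(w,w)\geq0,\qquad \mathrm{R}_w\leq\Ric(w,w)\,\mathrm{Id},\qquad \tr\mathrm{R}_w^+\leq\lambda\,\Ric(w,w).$$
\end{lma}
\begin{proof}
Let $w\neq 0$, and let $\mu_1\leq\dots\leq\mu_{n-1}$ be the eigenvalues of $\mathrm{R}_w$ on $w^\perp$. The assumption says $\mu_1+\dots+\mu_{n-2}\geq0$. Hence $0\leq\mu_{n-1}\leq\Ric(w,w)$, which gives the first two inequalities. If $\mu_1\geq0$, then $\tr\mathrm{R}_w^+=\Ric(w,w)$. Otherwise at most $n-2$ eigenvalues are positive, and each is at most $\Ric(w,w)$.
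\end{proof}

Fix $w\in TM$, and let $A(s)$ be the matrix of $\mathrm{R}_{\dot\gamma_w(s)}$ in a parallel orthonormal frame. Equip $\mathcal H_0=H_0^1([0,1],\R^n)$ with the inner product $(Z,Z_1)=\int_0^1\langle Z',Z_1'\rangle\,ds$. Define a self-adjoint operator $\mathcal K$ on $\mathcal H_0$ by
$$(\mathcal KZ,Z_1)=\int_0^1\langle AZ,Z_1\rangle\,ds .$$
The index form of $\gamma_w$ is $((I-\mathcal K)Z,Z)$. Thus $\ind(w)$ is the number of eigenvalues $\kappa_j$ of $\mathcal K$ which exceed $1$. Since the inclusion $\mathcal H_0\to L^2$ is Hilbert-Schmidt, $\mathcal K$ is of trace class. Using the sine basis and $\sum_{j\geq1}2(j\pi)^{-2}\sin^2(j\pi s)=s(1-s)$, we find
\begin{equation}\label{eq:T}
\sum_j\kappa_j=T(w):=\int_0^1s(1-s)\,\Ric(\dot\gamma_w,\dot\gamma_w)\,ds .
\end{equation}

The next Lemma is the Gelfand-Yaglom formula \cite{GY}. We include a proof, using the basic properties of Fredholm determinants \cite[Chapter 3]{Simon}.

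\begin{lma}\label{lma:det}
$J(w)=\prod_j|1-\kappa_j|$.
\end{lma}
\begin{proof}
We have $J(w)=|\det Y(1)|$, where $Y''+AY=0$, $Y(0)=0$ and $Y'(0)=I$. On $\mathcal H=\{Z\in H^1:Z(0)=0\}$, put
$$(\mathcal SZ)(s)=\int_0^s(s-t)A(t)Z(t)\,dt,\qquad \mathcal EZ=(\mathcal SZ)(1).$$
Let $\mathcal L:\R^n\to\mathcal H$ be given by $(\mathcal L\xi)(s)=s\xi$. Then $\mathcal K=\mathcal L\mathcal E-\mathcal S$ on $\mathcal H_0$. The same formula extends $\mathcal K$ to $\mathcal H$ with range in $\mathcal H_0$, and this does not change $\det(I-\mathcal K)$. The operator $\mathcal S$ is of trace class. Being of Volterra type, it has no non-zero eigenvalue, so $\det(I+\mathcal S)=1$. Since $(I+\mathcal S)(Y\xi)=\mathcal L\xi$, we have $\mathcal E(I+\mathcal S)^{-1}\mathcal L=I-Y(1)$. Therefore
$$\prod_j(1-\kappa_j)=\det(I+\mathcal S-\mathcal L\mathcal E)=\det\big(I-\mathcal E(I+\mathcal S)^{-1}\mathcal L\big)=\det Y(1).$$
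\end{proof}

We now come to the key estimate. No smallness of the curvature is assumed.

\begin{prop}\label{prop:Jac}
For every $w\in TM$, the following hold.
\begin{enumerate}
\item[(a)] If $\ind(w)=0$, then $J(w)\geq1-\lambda T(w)$.
\item[(b)] If $\ind(w)\geq1$, then $T(w)>1$.
\item[(c)] If $\ind(w)=1$, then $J(w)\leq T(w)-1$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) The operator $\mathcal K$ is bounded above by the non-negative operator defined in the same way from $A^+$. By Lemma~\ref{lma:alg},
$$\sum_j\kappa_j^+\leq\int_0^1s(1-s)\tr A^+\,ds\leq\lambda T(w).$$
Since all $\kappa_j\leq1$, Lemma~\ref{lma:det} gives $J(w)\geq\prod_j(1-\kappa_j^+)\geq1-\sum_j\kappa_j^+$.

(b) For $Z\in\mathcal H_0$, the Cauchy-Schwarz inequality on $[0,s]$ and on $[s,1]$ gives $|Z(s)|^2\leq s(1-s)(Z,Z)$. By Lemma~\ref{lma:alg},
$$(\mathcal KZ,Z)\leq\int_0^1\Ric(\dot\gamma_w,\dot\gamma_w)|Z|^2\,ds\leq T(w)\,(Z,Z).$$
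So the largest eigenvalue $\kappa_1$ satisfies $1<\kappa_1\leq T(w)$.

(c) For $j\neq1$ we have $0\leq1-\kappa_j\leq e^{-\kappa_j}$. Hence Lemma~\ref{lma:det}, \eqref{eq:T} and $\kappa_1\leq T(w)$ give
$$J(w)\leq(\kappa_1-1)\,e^{\kappa_1-T(w)}\leq T(w)-1 .$$
\end{proof}

Combining this with the previous section, we obtain a counting inequality.

\begin{prop}\label{prop:count}
Let $a,\rho,h>0$ and $b=a+2\rho+h$. For $x\in B(\rho)$ and an open set $U\subset M$, put $U_x(t)=\{w\in T_xM:|w|<t,\ \exp_xw\in U\}$. Then
$$|U_x(a)|\leq\int_Um_{h,a+\rho}\dv+\lambda\int_{U_x(b)}T(w)\,dw .$$
\end{prop}
\begin{proof}
By Sard's Theorem and Lemmas~\ref{lma:Morse}, \ref{lma:move} and \ref{lma:Dh},
$$N^0_{x,y}(a)-N^1_{x,y}(b)\leq m_{h,a+\rho}(y)$$
for almost every $y$. We integrate over $U$ and use the area formula:
$$\int_{U_x(a)}J\,(\mathbf 1_{\ind=0}-\mathbf 1_{\ind=1})\,dw-\int_{U_x(b)\setminus U_x(a)}J\,\mathbf 1_{\ind=1}\,dw\leq\int_Um_{h,a+\rho}\dv .$$
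By Proposition~\ref{prop:Jac}, the first integrand is at least $1-\lambda T$, whatever the index is. The second integrand is at most $\lambda T$.
\end{proof}

It remains to average $T$. The geodesic flow preserves the Liouville measure. Hence for measurable $\phi\geq0$ on $TM$ and $s\in[0,1]$,
\begin{equation}\label{eq:Liouville}
\int_{B(\rho)}\int_{|w|<b}\phi(\dot\gamma_w(s))\,dw\dv\leq\int_{B(\rho+b)}\int_{|w|<b}\phi(w)\,dw\dv .
\end{equation}
We take $\phi(w)=\Ric(w,w)$, whose integral over $\{|w|<b\}$ is $\omega_nb^{n+2}\mathcal R/(n+2)$. Since $\int_0^1s(1-s)\,ds=\frac16$ and $\lambda\leq 6(n+2)$, we get
\begin{equation}\label{eq:avg}
\lambda\int_{B(\rho)}\int_{|w|<b}T(w)\,dw\dv\leq\omega_nr^n\,V(r)\,k(x_0,r),\qquad r=\rho+b .
\end{equation}

\section{Application to Gap Theorem}

In this section we keep the assumptions $n\geq 3$ and $\Ric_{n-2}\geq0$, and write $k_\infty=\liminf_{r\to+\infty}k(x_0,r)$.

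\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Fix $\delta\in(0,\frac13)$ and $\e>0$, and take $h$ from Lemma~\ref{lma:theta}. For large $r$, we apply Proposition~\ref{prop:count} with
$$U=M,\qquad\rho=\delta r,\qquad a=(1-3\delta)r-h,$$
so that $\rho+b=r$. We average over $x\in B(\rho)$ and divide by $\omega_nr^n$. By \eqref{eq:theta}, Lemma~\ref{lma:theta} and \eqref{eq:avg},
$$\Big(1-3\delta-\frac hr\Big)^n\leq\AVR(\tilde g)+\e+\frac{V(r)}{V(\delta r)}\,k(x_0,r).$$
Volume comparison gives $V(r)\leq\delta^{-n}V(\delta r)$. Letting $r\to+\infty$ along a sequence which realizes $k_\infty$, and then $\e\to0$, we obtain
\begin{equation}\label{eq:rough}
(1-3\delta)^n\leq\AVR(\tilde g)+\delta^{-n}k_\infty\quad\text{for all }\delta\in(0,\tfrac13).
\end{equation}
If $k_\infty=0$, we let $\delta\to0$ and find $\AVR(\tilde g)=1$. By the equality case of volume comparison, $(\tilde M,\tilde g)$ is the Euclidean space.
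\end{proof}

To obtain the linear bound, we pass to the universal cover. The following Lemma is known, see \cite{KW} and \cite[Lemma 2.2]{CL2}.

\begin{lma}\label{lma:cover}
For all $r>0$, we have $k_{\tilde g}(\tilde x_0,r)\leq3^nk_g(x_0,r)$.
\end{lma}
\begin{proof}
Let $\nu_r(y)$ be the number of lifts of $y$ in $\tilde B(r)=B_{\tilde g}(\tilde x_0,r)$. For $y,y'\in B(r)$, lifting a path of length less than $2r$ from $y$ to $y'$ shows $\nu_r(y)\leq\nu_{3r}(y')$. Averaging over $y'$ gives
$$\nu_r(y)\leq\frac{\V(\tilde B(3r))}{V(r)}\leq3^n\,\frac{\V(\tilde B(r))}{V(r)}.$$
The result follows since $\int_{\tilde B(r)}\mathcal R_{\tilde g}=\int_{B(r)}\nu_r\,\mathcal R_g$.
\end{proof}

We now count geodesics with both end points in the same ball. Let
$$W_\rho=\{w\in TM:\ |w|<6\rho,\ \gamma_w(0)\in B(\rho),\ \gamma_w(1)\in B(\rho)\},$$
and let $W'_\rho=W_\rho\cap\{|w|<3\rho\}$.

\begin{lma}\label{lma:chords}
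If $v=\AVR(g)>0$, then $\liminf_{\rho\to+\infty}\rho^{-2n}|W_\rho'|\geq\omega_n^2v$.
\end{lma}
\begin{proof}
We use the following result of Colding-Minicozzi \cite[Section 2]{CM}, valid for $n\geq 3$ under $\Ric\geq0$ and Euclidean volume growth. If $G$ is the minimal positive Green's function with pole $x_0$, then a constant multiple $u$ of $G^{1/(2-n)}$ satisfies $u/d(x_0,\cdot)\to1$ at infinity, and
$$\lim_{r\to+\infty}\fint_{B(r)}\Big(\big||\nabla u|^2-1\big|^2+|\nabla^2u^2-2g|^2\Big)\dv=0 .$$
Let $f=u^2/2$. For almost every $w\in T_xM$, $x\neq x_0$, the geodesic $\gamma_w$ misses $x_0$, and Taylor's formula gives
\begin{align*}
f(\exp_xw)-\tfrac12|w+\nabla f(x)|^2&=f(x)\big(1-|\nabla u|^2(x)\big)\\
&\quad+\int_0^1(1-s)(\nabla^2f-g)(\dot\gamma_w,\dot\gamma_w)\,ds .
\end{align*}
By \eqref{eq:Liouville}, the $L^1$ norm of the right hand side over $\{x\in B(\rho),\ |w|<3\rho\}$ is $o(\rho^{2n+2})$.

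Fix $\eta\in(0,1)$ and consider the set of $w\in T_xM$ with
$$x\in B(\rho),\qquad|\nabla f(x)|\leq2\rho,\qquad|w+\nabla f(x)|<(1-\eta)\rho .$$
The second condition removes only a volume $o(\rho^n)$ from $B(\rho)$. So this set has measure $(\omega_n^2v(1-\eta)^n+o(1))\rho^{2n}$, and $|w|<3\rho$ on it. By Chebyshev's inequality, $u(\exp_xw)<(1-\eta/2)\rho$ on this set, apart from a subset of measure $o(\rho^{2n})$. For large $\rho$, this inequality implies $\exp_xw\in B(\rho)$. Letting $\eta\to0$ completes the proof.
\end{proof}

\begin{prop}\label{prop:linear}
If $M$ is simply connected and $v=\AVR(g)>0$, then
$$\liminf_{\rho\to+\infty}\ \lambda\,\rho^{-2n}\int_{W_\rho}T\,dw\dv\geq\omega_n^2\,v(1-v).$$
\end{prop}
\begin{proof}
Let $\e>0$, take $h,r_0$ from Lemma~\ref{lma:theta}, and let $\rho>h+r_0$. We have $m_{h,4\rho}\geq1$ on $B(4\rho)$ and $V(4\rho)\geq v\omega_n(4\rho)^n$. Hence
\begin{align*}
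\int_{B(\rho)}m_{h,4\rho}\dv&\leq(v+\e)\omega_n(4\rho)^n-\big(V(4\rho)-V(\rho)\big)\\
&\leq V(\rho)+\e\omega_n(4\rho)^n .
\end{align*}
We apply Proposition~\ref{prop:count} with $U=B(\rho)$ and $a=3\rho$, so that $b<6\rho$. Integrating over $x\in B(\rho)$ gives
$$|W'_\rho|\leq V(\rho)^2+\e\omega_n(4\rho)^nV(\rho)+\lambda\int_{W_\rho}T\,dw\dv .$$
Now divide by $\rho^{2n}$, use Lemma~\ref{lma:chords}, and let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Let $v=\AVR(\tilde g)$. If $v=0$, then \eqref{eq:rough} with $\delta=\frac16$ gives $k_\infty\geq12^{-n}$. If $v>0$, we apply Proposition~\ref{prop:linear} and \eqref{eq:avg} on $\tilde M$, with $b=6\rho$ and $r=7\rho$. Together with Lemma~\ref{lma:cover}, they give
$$\omega_n^2\,v(1-v)\leq 7^{2n}\omega_n^2\,v\,\liminf_{r\to+\infty}k_{\tilde g}(\tilde x_0,r)\leq147^n\omega_n^2\,v\,k_\infty .$$
This proves \eqref{eq:quant}. The last assertion follows from \cite[Theorem A.1.11]{CC}: a complete $n$-manifold with $\Ric\geq0$ and asymptotic volume ratio at least $1-\delta(n)$ is diffeomorphic to $\R^n$.
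\end{proof}

\section{Sharp constant under non-negative sectional curvature}

In this section we assume $n\geq 3$, $\mathrm{K}\geq0$ and $v=\AVR(g)>0$. By the Heintze-Karcher inequality \cite{HK}, a soul of dimension $j$ forces $V(r)=O(r^{n-j})$. So the soul is a point, and $M$ is simply connected \cite{CG}. Thus Proposition~\ref{prop:linear} applies with $\lambda=1$, and our task is to estimate the integral of $T$ without loss.

As $\rho\to+\infty$, $(M,\rho^{-2}g,x_0)$ converges to its asymptotic cone $X$. This is a Euclidean cone and an $n$-dimensional Alexandrov space without boundary. We need two results on a sequence of complete $n$-manifolds with $\mathrm{K}\geq0$ which converges to an $n$-dimensional space.
\begin{enumerate}
\item[(A)] (Lebedeva-Petrunin \cite[Corollary 1.2]{LP}) The measures $\mathcal R\dv$ converge weakly to a locally finite measure.
\item[(B)] (Perelman-Petrunin, see \cite[Section 5.1]{Pet}) A limit $\gamma$ of unit speed geodesics, minimizing or not, is a quasigeodesic. That is, $\phi\circ\gamma$ is $\mu$-concave for every $\mu\in\R$ and every $\mu$-concave function $\phi$ on the limit.
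\end{enumerate}
Fact (A) applies to every sequence of scales. Hence the push-forward of $\mathcal R\dv$ by the distance from $x_0$, taken in $\rho^{-2}g$, has a limit as $\rho\to+\infty$, and this limit is homogeneous of degree $n-2$. In other words,
\begin{equation}\label{eq:L}
L=\lim_{r\to+\infty}r^{2-n}\int_{B(r)}\mathcal R\dv
\end{equation}
exists and is finite, see also \cite{Xu}. In particular $k(x_0,r)\to L/(\omega_nv)$.

Fix $\rho_i\to+\infty$. In the rest of this section, all quantities refer to $g_i=\rho_i^{-2}g$, and $d$ is the distance from $x_0$. We write $o(1)$ for a quantity which tends to zero as $i\to+\infty$, uniformly on balls of any fixed radius about $x_0$.

\begin{claim}\label{claim:f}
There are smooth functions $f_i,F_i$ with $\nabla^2f_i\leq g_i$ and $\nabla^2F_i\geq-2g_i$, both equal to $\frac12d^2+o(1)$. Their gradients are equal to $d\nabla d+o(1)$ almost everywhere.
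\end{claim}
\begin{proof}
By Toponogov's comparison, $\frac12d^2$ is $1$-concave and
$$F(x)=\sup_{y\in M}\big\{\tfrac14d(y)^2-\tfrac12d_{g_i}(x,y)^2\big\}$$
is $(-1)$-convex. The triangle inequality gives $F\leq\frac12d^2$. Since $X$ is a cone, for each $x$ there is $y$ with $d(y)=2d(x)+o(1)$ and $d_{g_i}(x,y)=d(x)+o(1)$. Hence $F=\frac12d^2+o(1)$.

By Greene-Wu \cite[Proposition 2.2]{GW79}, such functions can be uniformly approximated by smooth ones, with an arbitrarily small loss in the Hessian bound. This gives $F_i$ and, after multiplication by a constant tending to $1$, also $f_i$. Finally, suppose $\phi$ is $(-3)$-convex and $|\phi|\leq\e$ on a ball of radius $\sqrt\e$. If $\phi$ is differentiable at the centre, then $|\nabla\phi|\leq4\sqrt\e$ there. We apply this to $F_i-f_i$ and to $F_i-\frac12d^2$.
\end{proof}

By continuity, $|\nabla f_i|=d+o(1)$ everywhere. The next Claim says that the distance from $x_0$ along every geodesic is asymptotically Euclidean.

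\begin{claim}\label{claim:geo}
Uniformly for $z\in B(7)$ and $w\in T_zM$ with $|w|\leq6$,
$$d(\exp_zw)=|\nabla f_i(z)+w|+o(1).$$
\end{claim}
\begin{proof}
Take any such sequence $z_i,w_i$. For $t\in[-1,1]$, put
$$e_i(t)=f_i(z_i)+t\langle\nabla f_i,w_i\rangle+\tfrac12t^2|w_i|^2-f_i(\exp_{z_i}tw_i).$$
Then $e_i\geq0$ and $e_i(0)=0$. After passing to a subsequence, the geodesics and the functions $e_i$ converge. Let $\phi$ be half the squared distance from the vertex of $X$. Its second derivative along unit speed minimizing geodesics equals $1$, so (B) applies to both $\phi$ and $-\phi$. It follows that $\lim e_i$ is affine. Being non-negative on $[-1,1]$ and zero at $0$, it vanishes. Since $f_i=\frac12|\nabla f_i|^2+o(1)$, the Claim follows by taking $t=1$.
\end{proof}

We also need the radial Ricci curvature to vanish in the limit; compare \cite[Theorem 4.1]{Xu}.

\begin{claim}\label{claim:radial}
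$\int_{B(2)}\Ric(\nabla f_i,\nabla f_i)\dv\to0$.
\end{claim}
\begin{proof}
Let $H=g_i-\nabla^2f_i\geq0$. Take a smooth compactly supported $\phi\geq0$ on $[0,+\infty)$ with $\phi=1$ on $[0,3]$. By Claim~\ref{claim:f},
\begin{align*}
\int_M\phi(d)\tr H\dv&=\int_M\big(n\phi(d)+\phi'(d)\langle\nabla d,\nabla f_i\rangle\big)\dv\\
&\longrightarrow n\omega_nv\int_0^{+\infty}(s^n\phi)'\,ds=0 .
\end{align*}
So $\int_{B(3)}\tr H\to0$. The tensor $P=(\tr H)g_i-H$ is non-negative, and $\operatorname{div}P=\Ric(\nabla f_i,\cdot)$ by the Ricci identity. Let $\psi=\min\{1,(3-d)^+\}$. Using $\nabla^2F_i\geq-2g_i$, we obtain
\begin{align*}
\int_M\psi\,\Ric(\nabla f_i,\nabla F_i)\dv&=-\int_M\big(\psi\langle P,\nabla^2F_i\rangle+P(\nabla\psi,\nabla F_i)\big)\dv\\
&\leq C_n\int_{B(3)}\tr H\dv\longrightarrow0 .
\end{align*}
Finally, $\nabla F_i=\nabla f_i+o(1)$, $0\leq\Ric\leq\mathcal R\,g_i$, and $\int_{B(3)}\mathcal R$ is bounded by \eqref{eq:L}. The Claim follows.
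\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For $\zeta\in\R^n$ and $s\in[0,1]$, let
$$E(\zeta,s)=\{w\in\R^n:\ |\zeta-sw|<1,\ |\zeta+(1-s)w|<1\},$$
and define
$$Q(\zeta)=\int_0^1s(1-s)\int_{E(\zeta,s)}w\otimes w\,dw\,ds .$$
The function $Q$ is continuous, is $O(n)$-equivariant, and vanishes for $|\zeta|\geq1$. Thus
$$Q(\zeta)=q(|\zeta|)\,\mathrm{Id}+q_1(|\zeta|)\,|\zeta|^{-2}\,\zeta\otimes\zeta,$$
where $q,q_1$ are continuous and $q_1(0)=0$.

By scaling, the quantity in Proposition~\ref{prop:linear} at $\rho=\rho_i$ is the integral $I_i=\int_{W_1}T$ computed in $g_i$. By Liouville's Theorem,
$$I_i=\int_0^1s(1-s)\int_{B(7)}\int_{E_i(z,s)}\Ric(w,w)\,dw\dv(z)\,ds,$$
where $E_i(z,s)$ is the set of $w\in T_zM$ with $|w|<6$ such that $\exp_z(-sw)$ and $\exp_z((1-s)w)$ lie in $B(1)$. By Claim~\ref{claim:geo}, there are $\tau_i\to1$ with $E_i(z,s)\subset\tau_iE(\tau_i^{-1}\nabla f_i(z),s)$. Hence
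$$I_i\leq\tau_i^{n+2}\int_{B(7)}\big\langle\Ric,Q(\tau_i^{-1}\nabla f_i)\big\rangle\dv .$$
For large $i$, the integrand vanishes outside $B(2)$. For every $\e>0$ we have $|q_1(t)|\leq\e+C_\e t^2$, so the contribution of $q_1$ tends to zero by Claim~\ref{claim:radial} and \eqref{eq:L}. The contribution of $q$ is $\int q(d)\,\mathcal R\dv+o(1)$. By Proposition~\ref{prop:linear} and \eqref{eq:L},
\begin{equation}\label{eq:almost}
\omega_n^2\,v(1-v)\leq L\,(n-2)\int_0^1q(t)\,t^{n-3}\,dt .
\end{equation}

It remains to compute the last integral. The trace of $Q(\zeta)$ on $\zeta^\perp$ is $(n-1)q(|\zeta|)$, and that of $w\otimes w$ is $|\zeta\wedge w|^2/|\zeta|^2$. The substitution $x=\zeta-sw$, $y=\zeta+(1-s)w$ has Jacobian $1$ and satisfies $x\wedge y=\zeta\wedge w$. Therefore
$$(n-1)\int_{\R^n}\frac{q(|\zeta|)}{|\zeta|^2}\,d\zeta=\int_{|x|<1}\int_{|y|<1}\int_0^1\frac{s(1-s)\,|x\wedge y|^2}{|(1-s)x+sy|^4}\,ds\,dy\,dx .$$
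Let $\alpha$ be the angle between $x$ and $y$. We replace $s$ by the angle $\varphi$ between $x$ and $\zeta=(1-s)x+sy$. Since $d\varphi=|x\wedge y|\,|\zeta|^{-2}ds$, the law of sines turns the inner integral into
$$\int_0^\alpha\frac{\sin\varphi\,\sin(\alpha-\varphi)}{\sin\alpha}\,d\varphi=\frac12(1-\alpha\cot\alpha).$$
The angle $\alpha$ has density proportional to $\sin^{n-2}\alpha$ on $[0,\pi]$. By integration by parts, the mean of $\alpha\cot\alpha$ is $-1/(n-2)$. We conclude that
$$(n-1)\,n\omega_n\int_0^1q(t)\,t^{n-3}\,dt=\omega_n^2\,\frac{n-1}{2(n-2)} .$$
Now \eqref{eq:almost} becomes $L\geq2n\omega_n\,v(1-v)$, which is the desired inequality. The optimality of $2n$ is shown in Example~\ref{ex:cone}.
\end{proof}

\section{Examples}

The metrics below are well known. They show to what extent the statements above are optimal.

\begin{exm}\label{ex:cone}
Let $v\in(0,1)$. Let $\Sigma^2$ be a non-negatively curved plane which is a flat cone of angle $2\pi v$ outside a compact set, and let $M=\Sigma\times\R^{n-2}$. Then $\AVR(g)=v$, and $\int_\Sigma\mathcal R=4\pi(1-v)$ by the Gauss-Bonnet Theorem. Since $2\pi\omega_{n-2}=n\omega_n$,
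$$\lim_{r\to+\infty}k(x_0,r)=\frac{2n(1-v)}{v}.$$
Let $v\to1$. We see that $0$ cannot be replaced by a small positive bound in Theorem~\ref{thm:gap}, that the linear order in Theorem~\ref{thm:quant} is optimal, and that $2n$ cannot be increased in Theorem~\ref{thm:sharp}.
\end{exm}

\begin{exm}\label{ex:Ric}
For $n\geq4$, consider the Riemannian Schwarzschild metric on $\R^2\times\mathbb S^{n-2}$,
$$g=(1-t^{3-n})\,d\tau^2+(1-t^{3-n})^{-1}dt^2+t^2g_{\mathbb S^{n-2}},$$
where $t\geq1$ and $\tau$ has period $4\pi/(n-3)$. It is complete, Ricci-flat and not flat. It has $|\Rm|=O(t^{1-n})$, and $V(r)$ is comparable to $r^{n-1}$. Hence $r^2\fint_{B(r)}|\Rm|=O(r^{3-n}\log r)$ tends to zero.
\end{exm}

\begin{exm}\label{ex:collapse}
Following Cheeger \cite{Cheeger}, let $M^4$ be the quotient of the flat manifold $\mathbb C^2\times\mathbb S^1$ by the diagonal circle action. Then $M$ is diffeomorphic to $\R^4$, and the distance from the origin $x_0$ is $t=|z|$, $z\in\mathbb C^2$. The generator $\xi$ of the action satisfies $|\xi|^2=1+t^2$ and $|\nabla_e\xi|\leq|e|$. By O'Neill's formula, $0\leq\mathrm{K}\leq3/(1+t^2)$. The sphere of radius $t$ has area $2\pi^2t^3/\sqrt{1+t^2}$. Hence $k(x_0,\cdot)$ is bounded, although $M$ is simply connected and $\AVR(g)=0$. The products $M\times\R^{n-4}$ have the same properties.
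\end{exm}

\end{document}
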